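\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\D}{{\mathcal D}}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\Pm}{\mathcal P}
\newcommand{\A}{\mathbf A}
\newcommand{\V}{\mathbf V}
\newcommand{\q}{\mathbf q}
\newcommand{\bd}{\mathbf d}
\newcommand{\bs}{\mathbf s}
\newcommand{\bi}{\mathbf i}
\newcommand{\bg}{\mathbf g}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\tW}{\widetilde W_\D}
\newcommand{\Uad}{\mathcal U_{\rm ad}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

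\begin{document}

\title[GDM for the $p$-Laplace equation and its optimal control]{The gradient discretisation method for the $p$-Laplace equation and its optimal control: uniform $C^{1,\beta}$ estimates and super-convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-Laplace equation, $1<p<\infty$, with a bounded source on a convex polytope is approximated by gradient schemes. The discrete gradients are shown to be bounded and H\"older continuous down to the mesh scale, uniformly in the mesh, and to converge in $L^\infty$ at an algebraic rate. No angle condition is imposed on the mesh, and nothing is assumed about the critical points of the solution. From this we deduce, in dimensions two and three, an $\mathcal O(h^{1+\delta})$ super-convergence in $L^2$ for every $p<2$. An example shows that no such estimate holds for any $p>2$. Error estimates follow for optimal control of the $p$-Laplace equation, with or without a pointwise constraint on the gradient of the state. The results apply to conforming and non-conforming finite elements and to hybrid mimetic mixed schemes, on quasi-uniform and on algebraically graded meshes.
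\end{abstract}

\maketitle

\section{Introduction}

This paper deals with numerical schemes for the $p$-Laplace equation and for optimal control problems governed by it. We prove a discrete counterpart of the $C^{1,\beta}$ regularity theorem for this equation, with constants independent of the mesh. We then determine the values of $p$ for which the schemes super-converge in $L^2$, uniformly over bounded sources, and we apply both results to control problems.

We work within the gradient discretisation method (GDM) \cite{GDM}. A gradient discretisation (GD) supplies a space of unknowns, a reconstructed function and a reconstructed gradient. Inserting them in the weak formulation gives a gradient scheme. One analysis then covers conforming finite elements (FE), non-conforming FE and hybrid mimetic mixed (HMM) schemes.

Droniou, Nataraj and Shylaja \cite{DNS} used this framework to extend the super-convergence theorem of Meyer and R\"osch \cite{MR} for linear control problems. Their analysis rests on two properties of the scheme for the state equation: an $L^2$ error of higher order than the gradient error, and a maximum norm bound. They raise the possibility of treating the $p$-Laplace equation. The difficulty is that its linearisation has a coefficient of size $|\nabla y|^{p-2}$, which vanishes or blows up at the critical points of the state $y$. Such points always exist, they can fill a set of positive measure, and they move with the control. The usual arguments by Green's functions or by duality therefore do not apply.

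For linear equations, uniform gradient bounds for FE were proved in \cite{RS,GLRS}, extended to mildly graded meshes in \cite{DLSW}, and refined to pointwise, Campanato and related estimates in \cite{Dol,DRS,DRS2}. Maximum norm estimates for quasilinear equations, such as \cite{FR}, require a smooth solution along which the equation is uniformly elliptic. Uniform H\"older bounds for the discrete solution itself were obtained in \cite{DSS}, for uniformly elliptic problems on non-obtuse meshes. For the $p$-Laplacian, sharp error estimates are known in the natural energy distance \cite{BL,EL,DR,Kal}. Combined with inverse inequalities, they can bound the discrete gradient in dimension two, but not in higher dimensions, and they do not give its uniform convergence. To our knowledge, neither a mesh-uniform H\"older bound on the discrete gradient nor an $L^2$ estimate of order higher than one was available for $p\ne2$ without a non-degeneracy assumption. Control of equations of $p$-Laplace type was studied in \cite{CF}, and convergence of FE approximations in \cite{HW}. Error estimates under gradient constraints were obtained in \cite{DGH} for linear state equations.

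Our proof of the gradient estimate follows the compactness method of Avellaneda and Lin \cite{AL}, with the mesh size in the role of the period, and the blow-up technique of Evans \cite{Ev}. The use of Campanato spaces for FE goes back to Dolzmann \cite{Dol}. The super-convergence is proved without a dual problem. We use a test function that equals the error near the critical set and a smoothed error away from it.

The exponents that we obtain are not explicit, and we do not prove the analogue of the $\mathcal O(h^2)$ estimate of \cite{DNS} on post-processed controls. Proposition \ref{prop:lower} shows that the second-order estimate on the state, which underlies that result, is false over the class of bounded sources for all $p>3/2$, $p\neq2$.

The rest of this introduction describes the control problem and two instances of our results. Section \ref{sec:gdm} introduces the schemes and recalls the facts we need on the $p$-Laplacian. Section \ref{sec:main} states the main results and discusses their assumptions, and Section \ref{sec:proofs} proves them. Section \ref{sec:lower} gives the lower bound. Three auxiliary estimates are proved in an appendix, Section \ref{sec:app}.

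\subsection{The optimal control problem}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded convex open polytope, and let $1<p<\infty$. Set
\[
\A(\xi)=|\xi|^{p-2}\xi,\qquad \V(\xi)=|\xi|^{(p-2)/2}\xi,\qquad \Delta_py=\dv\A(\nabla y).
\]
We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the $L^2$ and $L^\infty$ norms on $\Om$, and $\av{v}{U}$ for the mean of $v$ over $U$. For $F\in L^\infty(\Om)$, there is a unique weak solution to
\begin{equation}\label{pde}
y\in W^{1,p}_0(\Om),\qquad -\Delta_py=F.
\end{equation}

Fix $f\in L^\infty(\Om)$, $y_d\in L^2(\Om)$, $u_d\in H^1(\Om)$, $\alpha>0$ and real numbers $a<b$. Let $\Uad=\{u\in L^2(\Om):a\le u\le b\}$, and let $Su$ solve \eqref{pde} with $F=f+u$. The control problem is to minimise
\begin{equation}\label{ocp}
j(u)=\tfrac12\|Su-y_d\|^2+\tfrac\alpha2\|u-u_d\|^2\quad\text{over } u\in\Uad \text{ with }\|\nabla Su\|_\infty\le\Gamma .
\end{equation}
Here $\Gamma\in(0,\infty]$, and $\Gamma=\infty$ means that the gradient is not constrained. If $\Gamma<\infty$, we assume that $f=0$ and $a\le0\le b$.

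\subsection{Two particular cases of the main results}

Take a quasi-uniform simplicial mesh of size $h$. Let $y_h$ be the approximation of \eqref{pde} by either
\begin{itemize}
\item conforming $\mathbb P_k$ FE of any fixed degree, or
\item non-conforming $\mathbb P_1$ FE,
\end{itemize}
and let $\nabla_h$ be the broken gradient. There are $\beta,\delta>0$ such that, whenever $\|F\|_\infty\le1$,
\begin{align*}
&\|\nabla_hy_h\|_\infty\le C,\quad\|\nabla_hy_h-\nabla y\|_\infty\le Ch^\beta&&\text{for all $p$ and $n$},\\
&\|y_h-y\|\le Ch^{1+\delta}&&\text{for $p<2$ and $n\le3$}.
\end{align*}
In the second case, if $\Gamma=\infty$, the optimal piecewise constant control of the scheme has a true cost within $\mathcal O(h^{1+\delta})$ of the minimum of \eqref{ocp}.

\section{The gradient discretisation method for the control problem}\label{sec:gdm}

A mesh is a finite partition of $\Om$ into open polytopal cells $K$. We set $h_K=\diam K$ and $h=\max_Kh_K$. We assume that the mesh has a conforming simplicial subdivision in which every simplex $T\subset K$ contains a ball of radius $h_K/\eta$. Consequently $|K|\simeq h_K^n$, cells that touch have comparable diameters, and each cell touches a bounded number of cells.

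\begin{definition}[Gradient discretisation]
A GD $\D$ consists of a finite family of nodes $(x_i)_{i\in\N}$ in $\overline\Om$ and of linear maps $\Pi_\D:X_\D\to L^\infty(\Om)$ and $\nabla_\D:X_\D\to L^\infty(\Om)^n$, where $X_\D=\R^\N$. The nodes of a cell $K$ are indexed by $\N_K=\{i:x_i\in\overline K\}$. Two cells sharing a face must have a common node, and a cell with a face on $\partial\Om$ must have a node on $\partial\Om$. The space $X_{\D,0}$ is made of the vectors that vanish at the nodes on $\partial\Om$.
\end{definition}

For $v\in X_\D$ and a continuous function $\phi$, we put
\[
\osc_Kv=\max_{i,j\in\N_K}|v_i-v_j|,\qquad I_\D\phi=(\phi(x_i))_i,\qquad \phi v=(\phi(x_i)v_i)_i .
\]
As in \cite{DNS}, the defect of conformity is
\[
\tW(\q,v)=\int_\Om(\Pi_\D v\,\dv\q+\nabla_\D v\cdot\q).
\]
The gradient scheme for \eqref{pde} is to find $y_\D\in X_{\D,0}$ such that
\begin{equation}\label{gs}
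\int_\Om\A(\nabla_\D y_\D)\cdot\nabla_\D v=\int_\Om F\,\Pi_\D v\qquad\forall v\in X_{\D,0}.
\end{equation}
Under Assumption (A1) below, it has a unique solution, by strict convexity.

Let $S_\D u$ solve \eqref{gs} with $F=f+u$. Let $\mathcal U_h$ be the space of piecewise constant functions on the mesh, and $\Pm$ the $L^2$ projection on it. The discrete control problem is to minimise
\begin{equation}\label{docp}
j_\D(u_h)=\tfrac12\|\Pi_\D S_\D u_h-y_d\|^2+\tfrac\alpha2\|u_h-u_d\|^2
\end{equation}
over the $u_h\in\Uad\cap\mathcal U_h$ with $\|\nabla_\D S_\D u_h\|_\infty\le\Gamma$. This set is compact and non-empty, so a minimiser exists.

\subsection{Known results on the $p$-Laplace equation}

Let $p_-=\min(p,2)$ and $p_+=\max(p,2)$. For $s\ge0$, the function $\varphi_s(t)=(s+t)^{p-2}t^2$ is convex on $[0,\infty)$. Moreover $\varphi_s(t)/t^{p_-}$ is non-decreasing and $\varphi_s(t)/t^{p_+}$ is non-increasing. Hence
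\begin{equation}\label{young}
\frac{\varphi_s(t)}{t}\,t'\le\iota\,\varphi_s(t)+\iota^{1-p_+}\varphi_s(t')\qquad(0<\iota\le1).
\end{equation}
With constants depending only on $p$, we have \cite{DE}
\begin{equation}\label{equiv}
(\A(\xi)-\A(\zeta))\cdot(\xi-\zeta)\simeq|\A(\xi)-\A(\zeta)|\,|\xi-\zeta|\simeq|\V(\xi)-\V(\zeta)|^2\simeq\varphi_{|\xi|}(|\xi-\zeta|).
\end{equation}

We use two regularity theorems. The first is the decay form of the interior $C^{1,\beta}$ theorem \cite{DSV}. There are $\gamma_1>0$ and $C$, depending only on $n$ and $p$, such that every $p$-harmonic $v\in W^{1,p}(B_R)$ satisfies, on concentric balls with $\rho\le R$,
\begin{equation}\label{dsv}
\av{|\V(\nabla v)-\av{\V(\nabla v)}{B_\rho}|^2}{B_\rho}\le C\Big(\frac\rho R\Big)^{2\gamma_1}\av{|\V(\nabla v)-\av{\V(\nabla v)}{B_R}|^2}{B_R}.
\end{equation}
The second is due to Cianchi and Maz'ya \cite{CM}. Since $\Om$ is convex, the solution to \eqref{pde} satisfies
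\begin{equation}\label{cm}
\|\A(\nabla y)\|_{H^1(\Om)}\le C(\Om,p)\|F\|.
\end{equation}

\section{Main results: gradient estimates and super-convergence}\label{sec:main}

We make the following assumptions, which are discussed in Section \ref{sec:disc}.

\begin{itemize}
\item[\bf(A1)] [\emph{Local stability and exactness}] For all cells $K$, all $i\in\N_K$ and all $v\in X_\D$,
\[
|\Pi_\D v-v_i|+h_K|\nabla_\D v|\le\eta\osc_Kv\ \text{ a.e. in }K,\qquad \osc_Kv\le\eta h_K\av{|\nabla_\D v|}{K}.
\]
Moreover, $\nabla_\D I_\D\ell=\nabla\ell$ for all affine functions $\ell$.
\item[\bf(A2)] [\emph{Limit-conformity}] $|\tW(\q,v)|\le\eta h\|\nabla\q\|\,\|\nabla_\D v\|$ for all $\q\in H^1(\Om)^n$ and $v\in X_{\D,0}$.
\item[\bf(A3)] [\emph{Grading}] For a given function $\kappa:(0,1]\to[1,\infty)$, all $\mu\in(0,1]$ and all cells $K,L$,
\[
h_L\le\kappa(\mu)h_K+\mu\dist(K,L).
\]
\end{itemize}
Taking $\q$ constant in (A2) gives the patch test
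\begin{equation}\label{patch}
\int_\Om\nabla_\D v=0\qquad\forall v\in X_{\D,0}.
\end{equation}
From now on, $X\lesssim Y$ means that $X\le CY$ with $C$ depending only on $\Om$, $p$, $\eta$ and $\kappa$.

\subsection{Uniform $C^{1,\beta}$ estimates}

\begin{theorem}[Regularity and uniform convergence of the discrete gradient]\label{th:reg}
Let $n\ge2$ and $1<p<\infty$, and assume {\rm(A1)--(A3)}. Let $y$ and $y_\D$ solve \eqref{pde} and \eqref{gs}, and set $\mathcal F=\|F\|_\infty^{1/(p-1)}$. There is $\beta\in(0,1)$, depending only on $\Om$ and $p$, such that
\begin{align}
\|\nabla_\D y_\D\|_\infty&\lesssim\mathcal F,\label{lip}\\
|\nabla_\D y_\D(x)-\nabla_\D y_\D(x')|&\lesssim\mathcal F\,(|x-x'|+h_K+h_L)^\beta,\label{hold}\\
\|\nabla_\D y_\D-\nabla y\|_\infty&\lesssim\mathcal F\,h^\beta.\label{unif}
\end{align}
Estimate \eqref{hold} holds for all cells $K,L$ and a.e. $x\in K$, $x'\in L$.
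\end{theorem}

\subsection{Super-convergence}

Here $n\le3$. We add a standard second-order consistency assumption, of the kind used in \cite{DN}.
\begin{itemize}
\item[\bf(A4)] For all $\psi\in H^2(\Om)\cap H^1_0(\Om)$ and $\q\in H^1(\Om)^n$,
\[
\|\Pi_\D I_\D\psi-\psi\|\le\eta h^2\|\psi\|_{H^2},\qquad|\tW(\q,I_\D\psi)|\le\eta h^2\|\q\|_{H^1}\|\psi\|_{H^2}.
\]
\end{itemize}

\begin{theorem}[Super-convergence for $p<2$]\label{th:super}
Let $n\le3$ and $1<p<2$, and assume {\rm(A1)--(A4)}. There is $\delta\in(0,1)$, depending only on $\Om$ and $p$, such that
\[
\|\Pi_\D y_\D-y\|\lesssim h^{1+\delta}\|F\|_\infty^{1/(p-1)}.
\]
\end{theorem}

The gradient error is $\mathcal O(h)$ in this setting, see \eqref{energy}, and this order is optimal for the lowest-order schemes. The next result shows that the restriction on $p$ cannot be removed, apart from the classical case $p=2$.

\begin{proposition}[Lower bound]\label{prop:lower}
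Let $p\ne2$, and consider conforming $\mathbb P_1$ FE on a regular quasi-uniform sequence of meshes with $h\to0$. There is $c>0$ such that, for each small $h$, some $F$ with $\|F\|_\infty\le1$ satisfies $\|\Pi_\D y_\D-y\|\ge c\,h^{1/(p-1)}$.
\end{proposition}

Thus, for $p>2$, the order over bounded sources is less than one. For $p<2$, we necessarily have $\delta\le(2-p)/(p-1)$, so the gain must vanish as $p\to2$.

\subsection{Error estimates for the control problem}

\begin{theorem}[Control estimates]\label{th:control}
Assume {\rm(A1)--(A3)}. The set $\mathcal M$ of global minimisers of \eqref{ocp} is non-empty. Let $j^*$ be the minimum, and let $\overline u_h$ be a global minimiser of \eqref{docp}. There are $r>0$ and $C$, depending only on $\eta$, $\kappa$ and the data of \eqref{ocp}, with the following properties.
\begin{enumerate}
\item For some $t\in(0,1]$ with $1-t\le Ch^r$, and with $t=1$ if $\Gamma=\infty$, the control $t\overline u_h$ is feasible for \eqref{ocp} and
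\[
|j_\D(\overline u_h)-j^*|+\big(j(t\overline u_h)-j^*\big)\le Ch^r.
\]
\item If $\Gamma=\infty$ and the assumptions of Theorem \ref{th:super} hold, one can take $r=1+\delta$.
\item If $j(u)\ge j^*+c_0\dist_{L^2}(u,\mathcal M)^2$ for some $c_0>0$ and all feasible $u$, then $\dist_{L^2}(\overline u_h,\mathcal M)\le C(1+c_0^{-1/2})h^{r/2}$.
\end{enumerate}
\end{theorem}

No differentiability of $S$ is used, and the first two items need no second-order condition.

\subsection{Discussion of (A1)--(A4)}\label{sec:disc}

Assumption (A3) holds with a constant $\kappa$ on quasi-uniform meshes. It also holds if
\[
h_K\simeq h_0(\dist(K,Z)+h_K)^\vartheta
\]
for some set $Z$ and some $0\le\vartheta<1$, with $\kappa$ independent of $h_0$. Indeed, $h_0\lesssim h_K^{1-\vartheta}$ in that case, so that $h_L\lesssim h_K+h_K^{1-\vartheta}(\dist(K,L)+h_L)^\vartheta$, and Young's inequality applies. Geometric grading is excluded.

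For conforming $\mathbb P_k$ FE, the nodes are the Lagrange nodes. Then (A1) follows by scaling, $\tW=0$, and (A4) is the usual interpolation estimate.

For non-conforming $\mathbb P_1$ FE, the nodes are the centroids $\overline x_\sigma$ of the faces $\sigma$. For HMM schemes, one adds a point $x_K$ in each cell. We assume in that case that the faces are convex and that $K$ is star-shaped with respect to $B(x_K,h_K/\eta)$. Assumptions (A1) and (A2) are the standard estimates for both methods \cite{GDM}.

Assumption (A4) holds for non-conforming $\mathbb P_1$ FE, and for the modified HMM scheme of \cite{DN}, whose reconstruction $\Pi_\D$ is piecewise affine. Its first estimate holds because $\Pi_\D$ reproduces affine functions. For the second, write
\[
\tW(\q,I_\D\psi)=\int_\Om(\Pi_\D I_\D\psi-\psi)\dv\q+\int_\Om(\nabla_\D I_\D\psi-\nabla\psi)\cdot\q .
\]
Replacing $\q$ by $\Pm\q$ in the last integral costs $\mathcal O(h^2)$. For both methods,
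\[
\int_K(\nabla_\D I_\D\psi-\nabla\psi)=\sum_{\sigma\subset\partial K}\bn_{K,\sigma}\int_\sigma(\psi(\overline x_\sigma)-\psi).
\]
These face terms are of second order and vanish on $\partial\Om$. After gathering by faces, they are multiplied by the jumps of $\Pm\q$, which gives (A4).

\section{Proof of the main results}\label{sec:proofs}

\subsection{A conforming companion and product rules}

For $v\in X_\D$, let $g(v)$ be the function equal on $K$ to $\sum_L\av{|\nabla_\D v|}{L}$, where $L$ runs over the cells touching $K$, including $K$ itself.

\begin{lemma}\label{lem:comp}
Assume {\rm(A1)}. There is a linear map $E:X_\D\to W^{1,\infty}(\Om)$ such that $Ev=0$ on $\overline K\cap\partial\Om$ whenever $v$ vanishes at the boundary nodes of the cells touching $K$. Moreover, a.e. in $K$ and for $i\in\N_K$,
\begin{align}
|Ev-v_i|+|Ev-\Pi_\D v|+h_K|\nabla Ev|&\lesssim h_Kg(v),\label{comp}\\
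|\nabla_\D(\phi v)-\phi\nabla_\D v|&\lesssim{\rm Lip}(\phi_{|\overline K})\max_{j\in\N_K}|v_j|,\label{prod1}\\
|\nabla_\D(\phi v)-\phi\nabla_\D v-Ev\nabla\phi|&\lesssim h_K\|\phi\|_{C^2}(|Ev|+g(v)).\label{prod2}
\end{align}
The constants depend only on $n$ and $\eta$.
\end{lemma}

\begin{proof}
For each vertex $z$ of the simplicial subdivision, choose a node of a cell touching $z$. If $z\in\partial\Om$, choose this node on $\partial\Om$. Let $Ev$ be the continuous piecewise affine function whose value at $z$ is the value of $v$ at that node. The cells around $z$ are connected through faces, and hence through common nodes. Therefore (A1) gives \eqref{comp}.

Fix $x\in K$. The vector $\phi v-\phi(x)v$ has components $(\phi(x_j)-\phi(x))v_j$, so \eqref{prod1} follows from (A1). Let $\ell$ be the affine function $\nabla\phi(x)\cdot(\,\cdot-x)$. For $j\in\N_K$, these components equal
\[
Ev(x)\ell(x_j)+Ev(x)\big(\phi(x_j)-\phi(x)-\ell(x_j)\big)+(\phi(x_j)-\phi(x))(v_j-Ev(x)).
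\]
The first term has discrete gradient $Ev(x)\nabla\phi(x)$. The other two are bounded by a multiple of $h_K^2\|\phi\|_{C^2}(|Ev(x)|+g(v))$. This proves \eqref{prod2}.
\end{proof}

In particular, $\|\Pi_\D v\|_{L^s}\lesssim\|\nabla_\D v\|_{L^s}$ for $v\in X_{\D,0}$ and $1\le s\le\infty$. We also record an inverse inequality. By (A1), $|\nabla_\D v-\xi|\lesssim\av{|\nabla_\D v-\xi|}{K}$ in $K$ for all $\xi\in\R^n$. Jensen's inequality for $\varphi_{|\xi|}$ and \eqref{equiv} then give
\begin{equation}\label{inverse}
|\V(\nabla_\D v)-\Lambda|^2\lesssim\av{|\V(\nabla_\D v)-\Lambda|^2}{K}\quad\text{a.e. in }K,\quad\forall\Lambda\in\R^n.
\end{equation}

\subsection{Decay of the excess}

Let $\Sigma$ be the set of points of $\partial\Om$ that belong to at least two facets of $\Om$. Write $\Om(z,r)=\Om\cap B(z,r)$. For $z\in\overline\Om$ and $r\le\diam\Om$, this set contains a ball of radius comparable to $r$, by convexity. Such a ball $B(z,r)$ is called \emph{standard} if it is of one of the following types. Each type comes with a space $\Xi$ of admissible slopes.
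\begin{itemize}
\item[I.] $B(z,r)\subset\Om$. Then $\Xi=\R^n$.
\item[II.] $z\in\partial\Om\setminus\Sigma$ and $\Om(z,r)$ is a half-ball with normal $\bn$. Then $\Xi=\R\bn$.
\item[III.] $z\in\Sigma$. Then $\Xi=\{0\}$.
\end{itemize}
Note that $\V(\Xi)=\Xi$. The excess of $y_\D$ in a standard ball is
\[
\E(z,r)=\min_{\xi\in\Xi}\av{|\V(\nabla_\D y_\D)-\V(\xi)|^2}{\Om(z,r)}.
\]

\begin{lemma}[One-step decay]\label{lem:decay}
Assume {\rm(A1)} and \eqref{patch}. There are $\gamma_0\in(0,1/2]$ and $C_0$, depending only on $\Om$ and $p$, such that for each $\theta\in(0,1/4)$ there is $\eps=\eps(\theta,\Om,p,\eta)\in(0,1)$ with the following property.

Let $B(z,r)$ be standard, let $\xi$ attain the minimum in $\E(z,r)$, and define $t\ge0$ by $\varphi_{|\xi|}(t)=\E(z,r)$. Suppose that all cells meeting $B(z,r)$ have diameter at most $\eps r$, and that $rt\|F\|_\infty\le\eps\E(z,r)$. Then
\[
\E(z,\theta r)\le C_0\theta^{2\gamma_0}\E(z,r).
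\]
\end{lemma}

\begin{proof}
The constants $\gamma_0$ and $C_0$ are specified in Step 4. Suppose that the claim fails for some $\theta$ and a sequence $\eps_k\to0$. We may assume that all the balls are of the same type. The discrete operators below are those of the $k$-th GD.

\textbf{Step 1}: normalisation.

We have $t_k>0$. Replace the solution by $y_\D(z_k+r_k\,\cdot)/(r_kt_k)$ and the source by $r_kt_k^{1-p}F(z_k+r_k\,\cdot)$. This preserves the scheme, (A1), \eqref{patch} and the hypotheses of the lemma. The ball becomes $B_1=B(0,1)$, the domain becomes a convex set $\Om_k$, and $t_k=1$. With $s_k=|\xi_k|$, define
\begin{align*}
\A_k(\zeta)&=(1+s_k)^{2-p}\big(\A(\xi_k+\zeta)-\A(\xi_k)\big),\\
\V_k(\zeta)&=(1+s_k)^{(2-p)/2}\big(\V(\xi_k+\zeta)-\V(\xi_k)\big),
\end{align*}
and $\varphi_k=(1+s_k)^{2-p}\varphi_{s_k}$, so that $\varphi_k(1)=1$.

Let $u_k$ be obtained from $y_\D$ by subtracting the interpolant of $\xi_k\cdot x+c_k$. For type I, we choose $c_k$ so that $Eu_k$ has zero mean in $B_{7/8}$. For types II and III, we take $c_k=0$, and then $u_k$ vanishes at the boundary nodes in $B_1$. Put $\zeta_k=\nabla_\D u_k$. By \eqref{patch}, constant fluxes drop out of the scheme. Hence
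\begin{equation}\label{blow}
\av{|\V_k(\zeta_k)|^2}{\Om_k\cap B_1}=1,\qquad\int_{\Om_k}\A_k(\zeta_k)\cdot\nabla_\D v=\int_{\Om_k}F_k\Pi_\D v\quad\forall v\in X_{\D,0},
\end{equation}
with $\|F_k\|_\infty\le\eps_k$. By \eqref{equiv}, $|\V_k(\zeta)|^2\simeq|\A_k(\zeta)||\zeta|\simeq\varphi_k(|\zeta|)$. We extend $\zeta_k$, $Eu_k$ and $g(u_k)$ by zero outside $\Om_k$.

Along a subsequence, the sets $\Om_k\cap B_1$ converge in the Hausdorff distance to a convex open set $O$. For type II, we use coordinates in which they all equal the upper half-ball. We may also assume that $(\A_k,\V_k,\varphi_k)$ converges locally uniformly to some $(\A_\infty,\V_\infty,\varphi_\infty)$, in one of two ways.
\begin{itemize}
\item[(a)] $\xi_k\to\xi$. The limits are given by the same formulas with $\xi$ in place of $\xi_k$. We set $q=p$.
\item[(b)] $s_k\to\infty$ and $\xi_k/s_k\to e\in\Xi$. Then $\A_\infty$ and $\V_\infty$ are the linear maps with matrices ${\rm Id}+(p-2)e\otimes e$ and ${\rm Id}+\frac{p-2}2e\otimes e$, and $\varphi_\infty(t)=t^2$. We set $q=2$.
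\end{itemize}
In both cases $\varphi_\infty(t)\simeq t^q$ for large $t$. Case (b) does not occur for type III.

\textbf{Step 2}: weak limit.

By \eqref{blow}, \eqref{comp} and Jensen's inequality,
\[
\int_{B_{7/8}}\big[\varphi_k(|\zeta_k|)+\varphi_k(g(u_k))+\varphi_k(|\nabla Eu_k|)\big]\lesssim1 .
\]
The extended function $Eu_k$ is Lipschitz in $B_{7/8}$. It either has zero mean there or vanishes on a half-ball. Since $\varphi_k(t)\ge t^{p_-}$ for $t\ge1$, a subsequence of $Eu_k$ converges to some $u$, weakly in $W^{1,p_-}(B_{7/8})$ and strongly in $L^{p_-}(B_{7/8})$. The limit vanishes outside $O$.

For $\phi\in C_c^\infty(B_{7/8})$, we have $\phi u_k\in X_{\D,0}$. Thus \eqref{patch} and \eqref{prod2} give $\int(\phi\zeta_k+Eu_k\nabla\phi)\to0$. It follows that $\zeta_k\rightharpoonup\nabla u$ in $L^{p_-}(B_{7/8})$.

Let $\varrho_\nu$ be a mollifier of radius $\nu<1/16$. Jensen's inequality gives
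\[
\int_{B_{13/16}}\varphi_k(|\nabla(\varrho_\nu*Eu_k)|)\lesssim1,\qquad\int_{B_{13/16}}\varphi_k(|Eu_k-\varrho_\nu*Eu_k|)\lesssim\nu .
\]
For fixed $\nu$, $\varrho_\nu*Eu_k\to\varrho_\nu*u$ in $C^1(\overline B_{13/16})$. Let $k\to\infty$ and then $\nu\to0$. We obtain $u\in W^{1,q}(B_{13/16})$ and, for every smooth $w$,
\begin{equation}\label{modular}
\limsup_k\int_{B_{3/4}}\varphi_k(|Eu_k-w|)\lesssim\int_{B_{3/4}}\varphi_\infty(|u-w|).
\end{equation}

\textbf{Step 3}: strong convergence.

Take $w\in C^\infty_c(O)$, and $\phi\in C_c^\infty(B_{3/4})$ with $0\le\phi\le1$ and $\phi=1$ on $B_{1/2}$. For large $k$, the vector $\phi(u_k-I_\D w)$ belongs to $X_{\D,0}$, and we use it in \eqref{blow}. By (A1), $|\nabla_\D I_\D w-\nabla w|\le C_w\eps_k$. Using \eqref{prod1} and \eqref{comp}, we find
\[
\int\phi\,\A_k(\zeta_k)\cdot(\zeta_k-\nabla w)\lesssim\int_{B_{3/4}}|\A_k(\zeta_k)|\big(|Eu_k-w|+\eps_kg(u_k)+C_w\eps_k\big)+C_w\eps_k .
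\]
We bound the right-hand side by \eqref{young} and \eqref{modular}. We then subtract $\int\phi\,\A_k(\nabla w)\cdot(\zeta_k-\nabla w)$, which converges by Step 2. In view of \eqref{equiv}, for all $\iota\in(0,1]$,
\begin{multline*}
\limsup_k\int_{B_{1/2}}|\V_k(\zeta_k)-\V_k(\nabla w)|^2\\
\lesssim\iota+\iota^{1-p_+}\int_{B_{3/4}}\varphi_\infty(|u-w|)+\Big|\int\phi\,\A_\infty(\nabla w)\cdot(\nabla u-\nabla w)\Big| .
\end{multline*}
Since $O$ is convex and $u$ vanishes outside $O$, we can let $w\to u$ in $W^{1,q}(B_{3/4})$. Then we let $\iota\to0$. This shows that
\begin{equation}\label{strong}
\V_k(\zeta_k)\to\V_\infty(\nabla u)\quad\text{in }L^2(B_{1/2}).
\end{equation}
In particular, $\int_{B_{1/2}}|\V_\infty(\nabla u)|^2\le|B_1|$.

The map $\V_\infty$ is injective and the $\V_k$ are uniformly coercive, so $\zeta_k\to\nabla u$ a.e. in $B_{1/2}$ along a subsequence. As $|\A_k(\zeta_k)|\lesssim1+|\V_k(\zeta_k)|^2$, Vitali's theorem gives $\A_k(\zeta_k)\to\A_\infty(\nabla u)$ in $L^1(B_{1/2})$. Testing \eqref{blow} with interpolants of functions in $C_c^\infty(O\cap B_{1/2})$ yields
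\[
\dv\A_\infty(\nabla u)=0\quad\text{in }O\cap B_{1/2}.
\]

\textbf{Step 4}: decay for the limit.

We claim that there are $\gamma_0\in(0,1/2]$ and $C_1$, depending only on $\Om$ and $p$, such that
\begin{equation}\label{limdecay}
\min_{\Lambda\in\Xi}\av{|\V_\infty(\nabla u)-\Lambda|^2}{O\cap B_\theta}\le C_1\theta^{2\gamma_0}.
\end{equation}
For type I and case (a), the function $u+\xi\cdot x$ is $p$-harmonic, and \eqref{limdecay} follows from \eqref{dsv}. For type I and case (b), $u$ solves a uniformly elliptic equation with constant coefficients, and \eqref{limdecay} follows from the interior bound on $D^2u$.

For type II, extend $u$ by odd reflection. Since $\xi$, or $e$, is normal to the flat boundary, the extension solves the same equation in $B_{1/2}$. The tangential components of $\V_\infty(\nabla u)$ are odd, so its mean over $B_\theta$ lies in $\Xi$. The estimate for type I thus gives \eqref{limdecay}.

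For type III, $\xi=0$ and $u$ is $p$-harmonic. Along a subsequence, $O$ lies in one of the finitely many wedges formed by two intersecting facets of $\Om$, translated so that its edge contains $0$. The opening of this wedge is less than $\pi$, and Lemma \ref{lem:edge} gives \eqref{limdecay}.

Finally, $\V(\xi_k)\in\Xi$, so that
\[
\frac{\E(z_k,\theta r_k)}{\E(z_k,r_k)}=\min_{\Lambda\in\Xi}\av{|\V_k(\zeta_k)-\Lambda|^2}{\Om_k\cap B_\theta}.
\]
By \eqref{strong} and \eqref{limdecay}, the upper limit of this ratio is at most $C_1\theta^{2\gamma_0}$. With $C_0=2C_1$, this is a contradiction.
\end{proof}

\subsection{Proof of the gradient estimates}

\begin{proof}[Proof of Theorem \ref{th:reg}]
We may assume that $F\neq0$. In Steps 1--3, we use the homogeneity of the scheme to normalise
\begin{equation}\label{normal}
\max\big(\|\nabla_\D y_\D\|_\infty,\|F\|_\infty^{1/(p-1)}\big)=1.
\end{equation}
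Write $\V_\D=\V(\nabla_\D y_\D)$, and fix a cell $K$ and a point $x\in K$.

\textbf{Step 1}: iteration.

Fix $\gamma\in(0,\gamma_0)$ and $\theta\in(0,1/4)$ with $C_0\theta^{2\gamma_0}\le\frac12\theta^{2\gamma}$. Let $\eps$ be given by Lemma \ref{lem:decay}. Consider a standard ball $B(z,r)$ with $|x-z|\le r$. By (A3), the cells that meet it have diameter at most $\kappa(\eps/4)h_K+\eps r/2$. This is at most $\eps r$ if $r\ge Mh_K$, where $M=2\kappa(\eps/4)/\eps$.

By \eqref{normal}, $\E(z,r)\le1$ and $|\xi|\le1$, so that $t\lesssim1$. If the hypothesis on $F$ in Lemma \ref{lem:decay} fails, we therefore have $\E(z,\theta r)\lesssim\E(z,r)\lesssim r$. In all cases,
\[
\E(z,\theta r)\le\tfrac12\theta^{2\gamma}\E(z,r)+Cr\qquad\text{if }r\ge\max(Mh_K,|x-z|).
\]
We iterate this inequality, recalling that $2\gamma<1$. For intermediate radii, and for radii between $h_K$ and $Mh_K$, we use the trivial bound $\E(z,\rho)\lesssim(r/\rho)^n\E(z,r)$. It follows that, if $B(z,R)$ is standard,
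\begin{equation}\label{iter}
\rho^{-2\gamma}\E(z,\rho)\lesssim1+R^{-2\gamma}\E(z,R)\qquad\text{for }\max(h_K,|x-z|)\le\rho\le R.
\end{equation}

\textbf{Step 2}: from the edges to the interior.

Set $\Phi(\rho)=\av{|\V_\D-\av{\V_\D}{\Om(x,\rho)}|^2}{\Om(x,\rho)}$. We prove that
\begin{equation}\label{camp}
\Phi(\rho)\lesssim\rho^{2\gamma}\qquad\forall\rho\ge h_K.
\end{equation}
Since $\Om$ is a convex polytope, there is $c_\Om\in(0,1]$ such that $B(z,c_\Om\dist(z,\Sigma))$ is of type II for all $z\in\partial\Om\setminus\Sigma$. Let $d=\dist(x,\partial\Om)$, $D=\dist(x,\Sigma)$ and $c_1=c_\Om/4$.

First let $\rho\ge\max(h_K,c_1D)$, and let $z'\in\Sigma$ be closest to $x$. Then $B(x,\rho)\subset B(z',(1+1/c_1)\rho)$. Apply \eqref{iter} at $z'$ with $R=\diam\Om$, and use $|\V_\D|\le1$ for larger radii. We obtain
\begin{equation}\label{edge}
\av{|\V_\D|^2}{\Om(x,\rho)}\lesssim\rho^{2\gamma}.
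\end{equation}

Next let $\max(h_K,d)\le\rho<c_1D$, and let $z\in\partial\Om$ be closest to $x$. Then $\dist(z,\Sigma)\ge D/2$, so $B(z,R)$ is of type II for $R=2c_1D$. This ball is contained in $B(x,2R)$, and \eqref{edge} gives $\E(z,R)\lesssim R^{2\gamma}$. By \eqref{iter}, $\Phi(\rho)\lesssim\E(z,2\rho)\lesssim\rho^{2\gamma}$.

We have now proved \eqref{camp} for all $\rho\ge\max(h_K,d)$. If $h_K\le\rho<d$, we apply \eqref{iter} to the ball $B(x,d)$, which is of type I. This completes the proof of \eqref{camp}.

\textbf{Step 3}: proof of \eqref{lip} and \eqref{hold}.

By \eqref{inverse} and \eqref{camp}, $|\V_\D(x)-\av{\V_\D}{\Om(x,h_K)}|\lesssim h_K^\gamma$ for a.e. $x\in K$. Summing the differences of means over dyadic radii gives
\begin{equation}\label{point}
|\V_\D(x)-\av{\V_\D}{\Om(x,\rho)}|\le C_2\rho^\gamma\qquad\forall\rho\ge h_K.
\end{equation}
Let $x'\in L$ and $\rho=|x-x'|+h_K+h_L$. By \eqref{camp} at $x'$, the means of $\V_\D$ over $\Om(x,\rho)$ and over $\Om(x',2\rho)$ differ by at most $C\rho^\gamma$. Hence $|\V_\D(x)-\V_\D(x')|\lesssim\rho^\gamma$. The inverse of $\V$ is H\"older continuous on bounded sets. Both \eqref{lip} and \eqref{hold} will therefore follow once we show that \eqref{normal} forces $\|F\|_\infty\gtrsim1$.

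If $\|F\|_\infty\ne1$, then $\|\V_\D\|_\infty=1$. Choose $x\in K$ satisfying \eqref{point} and $|\V_\D(x)|\ge1/2$, and define $\rho_0$ by $C_2\rho_0^\gamma=1/4$. If $h_K\le\rho_0$, then $|\av{\V_\D}{\Om(x,\rho_0)}|\ge1/4$. If $h_K>\rho_0$, we use \eqref{inverse} with $\Lambda=0$. In both cases $\|\V_\D\|\gtrsim1$. Taking $v=y_\D$ in \eqref{gs} gives
\[
1\lesssim\|\V_\D\|^2=\int_\Om F\,\Pi_\D y_\D\lesssim\|F\|_\infty\|\nabla_\D y_\D\|_{L^1}\lesssim\|F\|_\infty .
\]

\textbf{Step 4}: proof of \eqref{unif}.

We now normalise $\|F\|_\infty=1$. Apply \eqref{lip} and \eqref{hold} to conforming $\mathbb P_1$ FE on uniform refinements of a fixed triangulation of $\Om$. These approximations converge to $y$ in $W^{1,p}(\Om)$. Hence
\begin{equation}\label{cont}
\|y\|_{C^{1,\beta}(\overline\Om)}\lesssim1.
\end{equation}
Introduce the notation
\begin{gather*}
\boldsymbol\sigma=\A(\nabla y),\qquad\bs=\boldsymbol\sigma-\A(\nabla_\D y_\D),\qquad z=I_\D y-y_\D,\\
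\bd=\nabla y-\nabla_\D y_\D,\qquad\bi=\nabla y-\nabla_\D I_\D y .
\end{gather*}
Then $\nabla_\D z=\bd-\bi$, and $\|\bi\|_\infty\lesssim h^\beta$ by (A1). Since $\dv\boldsymbol\sigma=-F$, the error equation is
\begin{equation}\label{erreq}
\int_\Om\bs\cdot\nabla_\D v=\tW(\boldsymbol\sigma,v)\qquad\forall v\in X_{\D,0}.
\end{equation}
Take $v=z$. All gradients are bounded, so \eqref{equiv}, (A2) and \eqref{cm} give
\[
\int_\Om|\bd|^{p_+}\lesssim\int_\Om\bs\cdot\bd=\int_\Om\bs\cdot\bi+\tW(\boldsymbol\sigma,z)\lesssim h^\beta .
\]
By \eqref{hold} and \eqref{cont}, $\|\bd\|_\infty\lesssim\rho^\beta+\rho^{-n/p_+}\|\bd\|_{L^{p_+}}$ for $h\le\rho\le1$. The choice $\rho=h^{\beta/(2n)}$ proves \eqref{unif} for $h\le1$, after decreasing $\beta$. For $h>1$, \eqref{unif} follows from \eqref{lip} and \eqref{cont}.
\end{proof}

\subsection{Proof of the super-convergence estimate}

For each cell $K$, choose $x_K\in K$ and let $\omega_K=\Om(x_K,h_K)$. These sets are convex and contain a ball of radius comparable to $h_K$, so the Poincar\'e, Sobolev and Morrey inequalities hold on them with the usual scaling. By (A3), their overlap is bounded. Together with (A1), this gives, for $n\le3$ and $\psi\in H^2(\Om)$,
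\begin{equation}\label{interp}
\|\nabla_\D I_\D\psi-\nabla\psi\|+\Big(\sum_K|K|\big(\max_{\overline K}\psi-\min_{\overline K}\psi\big)^2\Big)^{1/2}\lesssim h\|\psi\|_{H^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:super}]
We normalise $\|F\|_\infty=1$ and keep the notation of Step 4 above. We may assume that $h$ is small. Let $m=|\V(\nabla y)-\V(\nabla_\D I_\D y)|^2$ and $\tau=(2-p)/2$.

\textbf{Step 1}: energy estimate.

By Lemma \ref{lem:interp}, $\|y\|_{H^2}\lesssim1$ and $\int_\Om m\lesssim h^2$. From \eqref{equiv} and \eqref{young},
\begin{equation}\label{absorb}
|\bs||\bi|\le\tfrac12\bs\cdot\bd+Cm .
\end{equation}
Since $p<2$ and the gradients are bounded, $|\bd|^2\lesssim\bs\cdot\bd$ and $|\bi|^2\lesssim m$. Take $v=z$ in \eqref{erreq} and use $|\tW(\boldsymbol\sigma,z)|\lesssim h\|\nabla_\D z\|$. This yields
\begin{equation}\label{energy}
\int_\Om\bs\cdot\bd+\|\bd\|^2+\|\nabla_\D z\|^2\lesssim h^2.
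\end{equation}

\textbf{Step 2}: isolating the critical set.

Let $\eps=h^k$, where $k\in(0,\beta/4]$ is chosen in Step 6. Below, $N$ denotes exponents that depend only on $\beta$ and may increase from line to line. By \eqref{unif} and \eqref{cont}, for small $h$, the quantities $|\bd|$, $|\bi|$ and the oscillation of $\nabla y$ over each $\omega_K$ are at most $\eps^3$. We also assume that $\eps\le1/2$.

Extending and mollifying $\nabla y$ gives a smooth field $\bg$ with $|\bg-\nabla y|\le\eps^3$ and $|\nabla\bg|\lesssim\eps^{-3/\beta}$. Let $\chi=\chi_0(|\bg|/\eps)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on $[0,2]$ and $\chi_0=0$ on $[3,\infty)$.

If $\chi\not\equiv0$ on $K$, then $|\nabla y|\le5\eps$ on $\omega_K$. On such a cell, \eqref{equiv} gives $|\bd|^2\lesssim\eps^{2\tau}\bs\cdot\bd$ and $|\bi|^2\lesssim\eps^{2\tau}m$. With \eqref{energy} and Lemma \ref{lem:interp}, we obtain
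\begin{equation}\label{degen}
\int_{\{\chi>0\}}\big(|\bd|^2+|\nabla_\D z|^2+m\big)\lesssim\eps^{2\tau}h^2 .
\end{equation}

If $\chi\not\equiv1$ on $K$, then $|\nabla y|\ge\eps$ on $K$, and hence
\begin{equation}\label{nondeg1}
|\bs|\lesssim\eps^{-1}|\bd|\quad\text{in }K.
\end{equation}
Where $\chi<1$, we have $|\bg|\ge2\eps$, and the segment from $\nabla y$ to $\nabla_\D y_\D$ lies within $2\eps^3$ of $\bg$. Since $|D^2\A(\xi)|\lesssim|\xi|^{p-3}$,
\begin{equation}\label{nondeg2}
|\bs-D\A(\bg)\bd|\lesssim\eps|\bd|\quad\text{on }\{\chi<1\}.
\end{equation}

\textbf{Step 3}: a smoothed error.

Define the symmetric matrix field
\[
Q=(1-\chi)D\A(\bg)+\chi\,\eps^{-\tau}{\rm Id}.
\]
Recall that $D\A(\xi)\ge(p-1)|\xi|^{p-2}{\rm Id}$. Therefore $Q\gtrsim{\rm Id}$ in $\Om$, $Q\gtrsim\eps^{-\tau}{\rm Id}$ on $\{\chi>0\}$, and $\|Q\|_{W^{1,\infty}}\lesssim\eps^{-N}$. Let $\psi\in H^1_0(\Om)$ solve
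\[
\psi-h\dv(Q\nabla\psi)=Ez,
\]
and set $X=\|Q^{1/2}\nabla\psi\|$. Then
\begin{equation}\label{Xbound}
\|\nabla\psi\|\lesssim X,\qquad\|\nabla\psi\|_{L^2(\{\chi>0\})}\lesssim\eps^{\tau/2}X.
\end{equation}
Testing the equation with $\psi-Ez$ gives
\begin{equation}\label{resolv}
h^{-1}\|\psi-Ez\|^2+X^2=\int_\Om Q\nabla\psi\cdot\nabla Ez .
\end{equation}
The right-hand side is at most $X^2+\|Q^{1/2}\nabla Ez\|^2$, and $\|\nabla Ez\|\lesssim h$ by \eqref{comp} and \eqref{energy}. This bounds $\|\psi-Ez\|$, and thus also $\dv(Q\nabla\psi)=(\psi-Ez)/h$. By Lemma \ref{lem:H2},
\begin{equation}\label{psi}
\|\psi-Ez\|\lesssim\eps^{-N}h^{3/2},\qquad\|\psi\|_{H^2}+\|Q\nabla\psi\|_{H^1}\lesssim\eps^{-N}h^{1/2}.
\end{equation}

\textbf{Step 4}: reduction to the flux error.

Let $\q=Q\nabla\psi$. Integration by parts gives
\begin{align*}
\int_\Om\q\cdot(\nabla_\D z-\nabla Ez)&=\tW(\q,z)+\int_\Om(Ez-\Pi_\D z)\dv\q,\\
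\int_\Om\q\cdot\bi&=\int_\Om(\Pi_\D I_\D y-y)\dv\q-\tW(\q,I_\D y).
\end{align*}
Both right-hand sides are $\mathcal O(h^2\|\q\|_{H^1})$. For the first, this follows from (A2), \eqref{comp} and \eqref{energy}, and for the second, from (A4). As $\nabla_\D z=\bd-\bi$, \eqref{resolv} and \eqref{psi} yield
\[
X^2\le\int_\Om Q\bd\cdot\nabla\psi+C\eps^{-N}h^{5/2}.
\]
We insert the definition of $Q$. The part with $1-\chi$ is treated by \eqref{nondeg2}. By \eqref{degen} and \eqref{Xbound}, the part with $\chi$ is bounded by a multiple of $\eps^{-\tau}\cdot\eps^\tau h\cdot\eps^{\tau/2}X$. Hence
\begin{equation}\label{reduce}
X^2\le\int_\Om(1-\chi)\bs\cdot\nabla\psi+C\eps^{\tau/2}hX+C\eps^{-N}h^{5/2}.
\end{equation}

\textbf{Step 5}: the test function.

Let $z'=z-I_\D\psi$, and take $v=I_\D\psi+\chi z'\in X_{\D,0}$ in \eqref{erreq}. We have
\[
\nabla_\D v=(1-\chi)\nabla_\D I_\D\psi+\chi\nabla_\D z+\mathbf r,\qquad\mathbf r=\nabla_\D(\chi z')-\chi\nabla_\D z'.
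\]
By \eqref{prod1}, $\mathbf r$ vanishes on the cells where $\chi$ is constant. On any cell $K$, \eqref{prod1} and \eqref{comp} give
\[
|\mathbf r|\lesssim\eps^{-N}\big(|Ez-\psi|+h_Kg(z)+\max_{\overline K}\psi-\min_{\overline K}\psi\big).
\]
From \eqref{psi}, \eqref{energy} and \eqref{interp}, we infer that
\begin{equation}\label{rest}
\|\mathbf r\|+\|\nabla_\D I_\D\psi-\nabla\psi\|\lesssim\eps^{-N}h^{3/2}.
\end{equation}
Both $\mathbf r$ and $1-\chi$ are supported in cells where \eqref{nondeg1} holds. Equation \eqref{erreq} therefore gives
\[
\int_\Om(1-\chi)\bs\cdot\nabla\psi\le\tW(\boldsymbol\sigma,I_\D\psi)+\tW(\boldsymbol\sigma,\chi z')-\int_\Om\chi\,\bs\cdot\nabla_\D z+C\eps^{-N}h^{5/2}.
\]
We estimate the three terms in turn. By (A4), \eqref{cm} and \eqref{psi},
\[
|\tW(\boldsymbol\sigma,I_\D\psi)|\lesssim\eps^{-N}h^{5/2}.
\]
By (A2), \eqref{degen}, \eqref{Xbound} and \eqref{rest},
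\[
|\tW(\boldsymbol\sigma,\chi z')|\lesssim h\|\chi\nabla_\D z-\chi\nabla_\D I_\D\psi+\mathbf r\|\lesssim\eps^\tau h^2+\eps^{\tau/2}hX+\eps^{-N}h^{5/2}.
\]
The last term is where monotonicity enters. By \eqref{absorb} and \eqref{degen},
\[
-\int_\Om\chi\,\bs\cdot\nabla_\D z=\int_\Om\chi(\bs\cdot\bi-\bs\cdot\bd)\le C\int_\Om\chi m\lesssim\eps^{2\tau}h^2.
\]

\textbf{Step 6}: conclusion.

Substituting these bounds in \eqref{reduce} gives
\[
X^2\lesssim\eps^{\tau/2}hX+\eps^\tau h^2+\eps^{-N}h^{5/2}.
\]
Choose $k=\min(\beta/4,1/(4N))$, with $N$ the largest exponent used above. Then $X\lesssim h^{1+\delta}$, where $\delta=\min(k\tau/2,1/8)$. Finally,
\[
\|y-\Pi_\D y_\D\|\le\|y-\Pi_\D I_\D y\|+\|\Pi_\D z-Ez\|+\|Ez-\psi\|+\|\psi\|.
\]
The first two terms are $\mathcal O(h^2)$, by (A4), \eqref{comp} and \eqref{energy}. The third is $\mathcal O(h^{5/4})$, by \eqref{psi}. The last is $\mathcal O(X)$, by Poincar\'e's inequality.
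\end{proof}

\subsection{Proof of the control estimates}

\begin{proof}[Proof of Theorem \ref{th:control}]
Here the constants may also depend on the data of \eqref{ocp}. By \eqref{cont}, $S(\Uad)$ is relatively compact in $C^1(\overline\Om)$. Passing to the limit in \eqref{pde} shows that $S$ maps weakly convergent sequences of $\Uad$ to convergent sequences of $C^1(\overline\Om)$. The direct method then provides some $\overline u\in\mathcal M$.

\textbf{Step 1}: discretisation of the state.

By \eqref{unif} and the discrete Poincar\'e inequality, uniformly for $u\in\Uad$,
\begin{equation}\label{c1}
|j(u)-j_\D(u)|+\|\nabla Su-\nabla_\D S_\D u\|_\infty\lesssim h^\beta .
\end{equation}
Under the assumptions of Theorem \ref{th:super}, we even have $|j(u)-j_\D(u)|\lesssim h^{1+\delta}$.

\textbf{Step 2}: discretisation of the control.

We have $\Pm\overline u\in\Uad$. Let $\pi=\overline u-\Pm\overline u$ and $w=S\overline u-S\Pm\overline u$. Test the difference of the two state equations with $w$. By \eqref{equiv}, \eqref{cont} and Poincar\'e's inequality on the sets $\omega_K$,
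\[
\int_\Om|\nabla w|^{p_+}\lesssim\int_\Om\pi\,(w-\Pm w)\lesssim h\|\pi\|\,\|\nabla w\|.
\]
Interpolation with \eqref{cont} gives $\|\nabla w\|_\infty\lesssim h^r$ for some $r\in(0,\beta]$. If $p<2$, we also get $\|w\|\lesssim h\|\pi\|$. Next,
\[
\|\Pm\overline u-u_d\|^2-\|\overline u-u_d\|^2=2\int_\Om\pi\,(u_d-\Pm u_d)-\|\pi\|^2 ,
\]
so that
\[
j(\Pm\overline u)-j^*\le C\|w\|+Ch\|\pi\|-\tfrac\alpha2\|\pi\|^2.
\]
The right-hand side is at most $Ch^r$ in general, and at most $Ch^2$ if $p<2$.

\textbf{Step 3}: conclusion.

If $\Gamma=\infty$, let $t=1$. Otherwise, let $t=(1+C_3h^r/\Gamma)^{1-p}$. In the latter case $f=0$, so both $S$ and $S_\D$ are positively homogeneous of degree $1/(p-1)$, and $t\,\Uad\subset\Uad$. For $C_3$ large enough, \eqref{c1} and Step 2 show that $t\overline u_h$ is feasible for \eqref{ocp} and that $t\Pm\overline u$ is feasible for \eqref{docp}. Multiplying a control by $t$ changes $j$ and $j_\D$ by $\mathcal O(h^r)$. Hence
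\[
j^*\le j(t\overline u_h)\le j_\D(\overline u_h)+Ch^r\le j_\D(t\Pm\overline u)+Ch^r\le j^*+C'h^r .
\]
This proves (1). The improved bounds of Steps 1 and 2 give (2) in the same way. Item (3) follows by applying the growth condition to $t\overline u_h$.
\end{proof}

\section{The limits of super-convergence}\label{sec:lower}

The example rests on a nonlinear effect: for $p\neq2$, the flux of a compactly supported function need not have zero mean.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $\rho$ be the gauge of the ball $B(e_1/2,1)$. It is positively homogeneous of degree one and smooth away from $0$. Take $\zeta\in C_c^\infty(1/2,1)$ with $\zeta\ge0$ and $\zeta\not\equiv0$, and set
\[
\psi(x)=\int_{\rho(x)}^\infty\zeta(s)^{1/(p-1)}\,ds .
\]
Then $\psi\in C^1_c(B(0,2))$, and $\A(\nabla\psi)=-\zeta(\rho)\A(\nabla\rho)$ is smooth. At the point $e_1/2+\bn$, with $|\bn|=1$, we have $\nabla\rho=\bn/(1+n_1/2)$. In polar coordinates adapted to $\rho$,
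\[
\mathbf m:=\int_{\R^n}\A(\nabla\psi)=-\int_0^\infty\zeta(s)s^{n-1}ds\int_{|\bn|=1}(1+n_1/2)^{2-p}\,\bn\,dS .
\]
The first component of $\mathbf m$ is non-zero, because $s\mapsto(1+s/2)^{2-p}$ is strictly monotone on $[-1,1]$.

Fix a ball $\omega\Subset\Om$, and let $\omega_h$ be the union of the simplices contained in $\omega$. In each such simplex $K$, choose $B(x_K,2r_K)\subset K$ with $r_K\simeq h$, and define
\[
y=\lambda_Kr_K\,\psi\big((x-x_K)/r_K\big),\qquad\text{where }\lambda_K^{p-1}r_K^n=h|K|.
\]
Set $y=0$ outside $\omega_h$. Since $\lambda_K^{p-1}\simeq h$, the source $F=-\Delta_py$ is bounded uniformly in $h$, and $\|y\|_\infty\le Ch^{1+1/(p-1)}$.

By construction, $\int_K\A(\nabla y)=h|K|\mathbf m$ for $K\subset\omega_h$. Every conforming $\mathbb P_1$ function $v$ vanishing on $\partial\Om$ thus satisfies
\[
\int_\Om Fv=h\int_{\omega_h}\mathbf m\cdot\nabla v.
\]
Therefore $Y_h=h^{-1/(p-1)}\Pi_\D y_\D$ is the Galerkin solution of $\Delta_pY=\dv(\mathbf 1_{\omega_h}\mathbf m)$. As $h\to0$, it converges in $W^{1,p}_0(\Om)$ to the solution of $\Delta_pY=\dv(\mathbf 1_\omega\mathbf m)$. This solution is not zero, since the right-hand side is not zero. Hence
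\[
\|\Pi_\D y_\D-y\|\ge ch^{1/(p-1)}-Ch^{1+1/(p-1)}.
\]
Multiplying $F$ by a fixed constant ensures that $\|F\|_\infty\le1$.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Decay at a convex edge}

Estimates of this kind are classical, see \cite{Tol}. We give a short proof with an explicit barrier.

\begin{lemma}\label{lem:edge}
Let $O$ be a convex open set contained in a wedge of opening $\omega<\pi$ whose edge contains $0$. Let $v\in W^{1,p}(B_{1/2})$ vanish outside $O$ and be $p$-harmonic in $O\cap B_{1/2}$. There are $\lambda>1$ and $C$, depending only on $n$, $p$ and $\omega$, such that
\[
\int_{B_\theta}|\nabla v|^p\le C\theta^{n+p(\lambda-1)}\int_{B_{1/2}}|\nabla v|^p\qquad\forall\theta\le1/4.
\]
\end{lemma}

\begin{proof}
Normalise the last integral to $1$. The functions $v^\pm$ are subsolutions in $B_{1/2}$ and vanish on a half-ball. By Poincar\'e's inequality and the local maximum estimate \cite[Chapter 3]{HKM}, $|v|\le C$ in $B_{3/8}$.

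Use cylindrical coordinates $(\varrho,\vartheta,x'')$ in which the wedge is $\{|\vartheta|<\omega/2\}$, and fix $k\in(1,\pi/\omega)$. Let $\mathcal B$ be the compact set of symmetric matrices whose eigenvalues lie between $\min(1,p-1)$ and $\max(1,p-1)$. We have
\[
D^2(\varrho\cos k\vartheta)=-(k^2-1)\varrho^{-1}\cos(k\vartheta)\,e_\vartheta\otimes e_\vartheta,
\]
and $\cos k\vartheta\ge\cos(k\omega/2)>0$ in the wedge. By continuity and homogeneity, there are $\lambda\in(1,2)$ and $c>0$ such that $B:D^2(\varrho^\lambda\cos k\vartheta)\le-c\varrho^{\lambda-2}$ in the wedge for all $B\in\mathcal B$.

For small $c'>0$, the function $\Psi=\varrho^\lambda\cos k\vartheta+c'|x''|^2$ thus satisfies $B:D^2\Psi<0$ in $O\cap B_1$ for all $B\in\mathcal B$. Its gradient does not vanish there, so $\Delta_p\Psi<0$. Moreover $\Psi\ge0$ on $\overline O$, and $\Psi$ has a positive lower bound on $\overline O\cap\partial B_{3/8}$. The comparison principle gives $|v|\le C\Psi\le C|x|^\lambda$ in $O\cap B_{3/8}$. Caccioppoli's inequality on $B_\theta\subset B_{3\theta/2}$ concludes the proof.
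\end{proof}

\subsection{Interpolation in the natural distance}

The next lemma is a version, for nodal interpolation in a GD, of the estimates in \cite{EL,DR}.

\begin{lemma}\label{lem:interp}
Let $n\le3$, $1<p<2$ and $\|F\|_\infty\le1$. Then $\|y\|_{H^2}\lesssim1$ and, with $\boldsymbol\sigma=\A(\nabla y)$,
\[
\int_K|\V(\nabla y)-\V(\nabla_\D I_\D y)|^2\lesssim h_K^2\int_{\omega_K}|\nabla y|^{2-p}|\nabla\boldsymbol\sigma|^2 .
\]
\end{lemma}

\begin{proof}
Let $p'=p/(p-1)>2$. We have $\nabla y=|\boldsymbol\sigma|^{p'-2}\boldsymbol\sigma$ and $\V(\nabla y)=|\boldsymbol\sigma|^{p'/2-1}\boldsymbol\sigma$. By \eqref{cm}, \eqref{cont} and the chain rule, $\|y\|_{H^2}\lesssim1$ and $|\nabla\V(\nabla y)|^2\lesssim|\nabla y|^{2-p}|\nabla\boldsymbol\sigma|^2$.

Define $\xi$ by $\V(\xi)=\av{\V(\nabla y)}{\omega_K}$. Let $\varphi=\varphi_{|\xi|}$, $t=|\nabla y-\xi|$ and $T=\av{t^{3p}}{\omega_K}^{1/(3p)}$. Since $3p>n$, (A1) and Morrey's inequality give $|\nabla_\D I_\D y-\xi|\lesssim T$ in $K$. If $T=0$, there is nothing to prove. Otherwise, $\varphi(t)^3\ge\varphi(T/2)^3(2t/T)^{3p}$ where $t\ge T/2$, and the set $\{t\ge T/2\}$ carries at least half of $\int_{\omega_K}t^{3p}$. Hence $\varphi(T)^3\lesssim\av{\varphi(t)^3}{\omega_K}$. By \eqref{equiv} and the embedding $H^1\subset L^6$, we have in $K$
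\[
|\V(\nabla_\D I_\D y)-\V(\xi)|^2\lesssim\av{|\V(\nabla y)-\V(\xi)|^6}{\omega_K}^{1/3}\lesssim h_K^2\av{|\nabla\V(\nabla y)|^2}{\omega_K}.
\]
The triangle and Poincar\'e inequalities complete the proof.
\end{proof}

\subsection{An $H^2$ estimate with polynomial constants}

\begin{lemma}\label{lem:H2}
Let $Q$ be a symmetric matrix field with $Q\ge c\,{\rm Id}$ and $\|Q\|_{W^{1,\infty}}\le\Lambda$, where $\Lambda\ge1$. If $\psi\in H^1_0(\Om)$ and $\dv(Q\nabla\psi)\in L^2(\Om)$, then
\[
\|\psi\|_{H^2}\le C(\Om,c)\,\Lambda^3\|\dv(Q\nabla\psi)\|.
\]
\end{lemma}

\begin{proof}
On a bounded convex domain, $\psi\in H^2$, and $\|D^2v\|\le\|\Delta v\|$ for all $v\in H^2\cap H^1_0$ \cite[Chapter 3]{Gri}. Linear maps preserve convexity. Hence $\|D^2v\|\le c^{-1}\|Q_0:D^2v\|$ for every constant symmetric matrix $Q_0\ge c\,{\rm Id}$.

Take a smooth partition of unity $(\phi_l)$ at scale $c'/\Lambda$, with $c'$ so small that $Q$ oscillates by at most $c/2$ on each support. Freezing $Q$ gives $\|D^2(\phi_l\psi)\|\le2c^{-1}\|Q:D^2(\phi_l\psi)\|$. Squaring and summing over $l$, we obtain
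\[
\|D^2\psi\|\le C\|\dv(Q\nabla\psi)\|+C\Lambda^3\|\psi\|_{H^1}.
\]
The energy estimate bounds $\|\psi\|_{H^1}$ by $C\|\dv(Q\nabla\psi)\|$.
\end{proof}

\end{document}
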